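\documentclass{amsart}
\usepackage{amssymb,amsmath,mathrsfs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\LL}{{\mathbb L}}
\newcommand{\F}{{\mathscr F}}
\newcommand{\G}{{\mathscr G}}
\newcommand{\HH}{{\mathscr H}}
\newcommand{\K}{{\mathscr K}}
\newcommand{\U}{{\mathscr U}}
\newcommand{\W}{{\mathscr W}}
\newcommand{\Y}{{\mathscr Y}}
\newcommand{\g}{\gamma}
\newcommand{\e}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\vp}{\varphi}
\newcommand{\n}{\Vert}
\newcommand{\lb}{\langle}
\newcommand{\rb}{\rangle}
\newcommand{\hh}{{\mathbf h}}
\DeclareMathOperator{\Dom}{Dom}
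\allowdisplaybreaks

\begin{document}

\title[Equivalence of laws and Krein's condition]
{Equivalence of laws and Krein's condition for SPDEs driven by a stationary Gaussian noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all stationary Gaussian time correlations for which two classes of nonlinear SPDEs have the strong Feller property: reaction-diffusion systems forced in an arbitrarily small open set, and the 2D Navier--Stokes equations forced in all modes. If the spectral density of the noise satisfies Krein's condition, the law of the trajectory after any positive time is continuous in the initial datum in total variation. For Lipschitz reactions and for Navier--Stokes these laws are then all equivalent. If the condition fails, they are pairwise singular. No regularity of the spectral measure is assumed. Under a slightly stronger condition, dissipative equations converge in total variation to a unique stationary solution.
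\end{abstract}

\maketitle

\section{Introduction}\label{sec:1}

Much of the classical ergodic theory of stochastic evolution equations rests on two properties: solutions issued from different points have equivalent laws, and these laws depend on the starting point in the strong Feller sense (see \cite{DZ2} and, for the Navier--Stokes equations, \cite{Fe,FM}). Both have their origin in control theory. For the linear equation
\begin{equation}\label{lin}
dZ^x_t=AZ^x_t\,dt+B\,dW_t,\qquad Z^x_0=x,
\end{equation}
with a Wiener process $W$, either property holds at time $T$ precisely when the system
\begin{equation}\label{con}
y'=Ay+Bu,\qquad y(0)=x,
\end{equation}
is null controllable in time $T$ by square integrable controls \cite{DZ}.

Maslowski and van Neerven \cite{MN} extended this criterion to other Gaussian noises, with a space of controls that depends on the noise. They verified it in several examples with a fractional Brownian motion (fBm). By a Girsanov transformation they passed to fBm-driven equations
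\begin{equation}\label{sem}
dX^x_t=(AX^x_t+F(X^x_t))\,dt+B\,dW_t,\qquad X_0^x=x,
\end{equation}
in which $F$ takes values in the range of $B$. This leaves the underlying question open: for which noises does a nonlinear parabolic equation have the two properties?

We answer this question for reaction-diffusion systems with a localised noise and for the 2D Navier--Stokes equations with a spatially non-degenerate noise. The process is not Markov, so, following Hairer and Ohashi \cite{HO}, we consider the law of the entire trajectory after time $T$. Let $\dot W$ be stationary and let $f$ be the density of the absolutely continuous part of its spectral measure. Our main result, Theorem \ref{thm:main}, states that the strong Feller property holds if and only if
\begin{equation}\tag{K}\label{K}
\int_\R\frac{\log f(\tau)}{1+\tau^2}\,d\tau>-\infty .
\end{equation}
For Lipschitz reactions and for Navier--Stokes the same condition characterises equivalence of laws. This is Krein's condition from prediction theory \cite{Kr}. It admits every fBm, as well as noises with $C^\infty$ paths and very long memory. No range condition on $F$ is imposed.

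For non-Markovian Gaussian noise in finite dimensions we refer to \cite{Ha,HO,PR}, and to \cite{Ha2} for spectral conditions in discrete time. Mixing in the dual-Lipschitz metric for PDEs with bounded non-Markovian forcing was obtained in \cite{GK,KS}. For degenerate white noise, Liu and Xiang proved the strong Feller property of a linear heat equation \cite{LX1} and an asymptotic version of it for semilinear equations with localised forcing \cite{LX2}; see also \cite{LXZ}. The noise in \cite{LX1,LX2} has finite rank, which our nonlinear results do not allow. Null controls of Gevrey class were constructed for the free heat equation in \cite{MRR}. Here we need controls in an arbitrary class allowed by \eqref{K}, for equations whose coefficients are merely bounded in time.

In Section \ref{sec:2} we treat linear equations. Under \eqref{K} the minimal time for equivalence of laws turns out to be the minimal time for $L^2$ null controllability; in particular it does not depend on the Hurst parameter. Section \ref{sec:3} contains the main analytic step: a parabolic equation remains observable when its output is passed through any outer filter. The proof combines a Carleman estimate in the manner of Fursikov and Imanuvilov \cite{FI}, whose time weight is built from $f$, with H\"ormander's $\bar\partial$-estimate.

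In Sections \ref{sec:4} and \ref{sec:5} we deduce the main theorem and convergence to equilibrium. The idea of compensating a change of the initial datum by a shift of the noise is well known, see e.g.\ \cite{HM}. Our shifts are anticipating, and Ramer's theorem \cite{Ra} takes the place of Girsanov's.

\section{Null controllability and Krein's condition}\label{sec:2}

\subsection{The noise}
Let $H$ be a real separable Hilbert space and $\sigma$ a symmetric measure on $\R$ with $\int(1+\tau^2)^{-1}d\sigma<\infty$. Let $f$ be the density of its absolutely continuous part. The noise is the centred Gaussian family $W(\vp)=\int[\vp,dW]_H$, indexed linearly by the compactly supported $\vp:\R\to H$ of bounded variation, with
$$\E W(\vp)^2=\frac1{2\pi}\int_\R\n\widehat\vp(i\tau)\n_H^2\,d\sigma(\tau),\qquad \widehat\vp(\zeta)=\int e^{-\zeta t}\vp(t)\,dt .$$
For a cylindrical fBm with Hurst parameter $\beta$ one has $d\sigma=c_\beta|\tau|^{1-2\beta}d\tau$. For $J\subset\R$ we let $\F_J$ be generated by the $W(\vp)$ with $\vp=0$ off $J$.

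We recall two classical facts \cite{DM,Kr}. If \eqref{K} fails, then for all $T$ and $e\in H$ the scalar noise $[W,e]_H$ lies in the closed linear span of its increments after time $T$. Secondly, if $w\ge0$ is even, $\int w(1+\tau^2)^{-1}d\tau<\infty$ and $e^{-w}\in L^2$, there is a real $k\in L^2(\R_+)$ with
\begin{equation}\label{outer}
-\log|\widehat k(\zeta)|=Pw(\zeta):=\int P(\zeta,\tau)w(\tau)\,d\tau,\qquad P(\zeta,\tau)=\frac{\operatorname{Re}\zeta}{\pi|\zeta-i\tau|^2},
\end{equation}
for $\operatorname{Re}\zeta>0$. We call such a $k$ an \emph{outer kernel}. By dominated convergence, $Pw(\zeta)=o(|\zeta|)$ at infinity in each sector $|\arg\zeta|\le\theta<\pi/2$. Hence $0\in\operatorname{supp}k$, and Titchmarsh's convolution theorem gives, for $g\in L^1(a,b)$,
\begin{equation}\label{titch}
\int_s^bk(t-s)g(t)\,dt=0\ \text{ for a.e. }s\in(a,b)\quad\Longrightarrow\quad g=0.
\end{equation}

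For $h\in L^2(\R;H)$ put $\n h\n_f^2=\frac1{2\pi}\int\n\widehat h(i\tau)\n^2f(\tau)^{-1}d\tau$. If \eqref{K} holds and $k$ corresponds to $e^{-2w}=\min\{f,(1+\tau^2)^{-1}\}$, then the functions
\begin{equation}\label{controls}
h(t)=\int_0^\infty k(s)v(t+s)\,ds,\qquad v\in L^2(0,T;H)\ \text{ extended by zero},
\end{equation}
vanish for $t\ge T$ and satisfy $\n h\n_f\le\n v\n_{L^2}$.

Let $S$ be the semigroup generated by $A$ and write $S*g=\int_0^\cdot S(\cdot-s)g(s)\,ds$. We always assume that $Z_t=\int_0^tS(t-s)B\,dW_s$ has continuous paths in the state space $E$, a separable Banach space. Put $\Omega=\{\omega\in C([0,T];E):\omega(0)=0\}$.

\begin{lemma}\label{lem:cond}
For $J\subset\R$ we have $Z=m+G$ in $\Omega$, where $m$ is $\F_J$-measurable and $G$ is centred Gaussian and independent of $\F_J$. If $\n h\n_f<\infty$ and $h=0$ on $J$, then $S*Bh$ belongs to the reproducing kernel Hilbert space (RKHS) of $G$, with norm at most $\n h\n_f$.
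\end{lemma}

\begin{proof}
Take $m=\E(Z|\F_J)$. By Plancherel's theorem, $|\int[h,\vp]_H\,dt|\le\n h\n_f\n W(\vp)\n_{L^2}$. So the closed span of the noise contains a variable $\eta$ of norm at most $\n h\n_f$ with $\E\eta W(\vp)=\int[h,\vp]_H\,dt$. It is independent of $\F_J$, whence $\E\eta G=\E\eta Z=S*Bh$.
\end{proof}

\subsection{The linear equation}
Let $\mu_T^x$ be the law of $Z_T^x$ and $\bar\mu^x_T$ the law of $(Z^x_{T+t})_{t\ge0}$. Let $T_0\in[0,\infty]$ be the infimum of the times $T$ in which \eqref{con} is null controllable with controls in $L^2(0,T;H)$.

\begin{theorem}\label{thm:lin}
Let $E$ be a Hilbert space, let $S$ be compact and analytic, and let $B\in\mathscr L(H,E)$.
\begin{enumerate}
\item[\rm(i)] If $T<T_0$, the measures $\mu_T^x$, $x\in E$, are not all equivalent.
\item[\rm(ii)] If $T>T_0$ and \eqref{K} holds, the measures $\bar\mu^x_T$, $x\in E$, are equivalent, and hence so are the $\mu^x_T$.
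\item[\rm(iii)] If \eqref{K} fails, the measures $\bar\mu_T^x$, $x\in E$, are pairwise singular for every $T$.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) If the $\mu^x_T$ are equivalent, $S(T)$ maps $E$ boundedly into the RKHS of $Z_T$. Thus for $e\in\Dom(A^*)$,
$$\n S^*(T)e\n^2\le C\,\E\lb Z_T,e\rb^2\le C\n B^*S^*(\cdot)e\n^2_{H^1(0,T;H)}.$$
Take $e=\int_0^\delta e^{-\kappa r}S^*(r)e_0\,dr$ with $\delta>0$ and $\kappa$ large. The right-hand side is at most $C\n B^*S^*(\cdot)e_0\n^2_{L^2(0,T+\delta;H)}$, while
$$S^*(T+\delta)e_0=(I-e^{-\kappa\delta}S^*(\delta))^{-1}(\kappa-A^*)S^*(\delta)\,S^*(T)e.$$
This yields the observability inequality dual to null controllability in time $T+\delta$. Hence $T\ge T_0$.

(ii) Let $\mathscr N$ be the space of those $x$ that can be steered to $0$ at time $T$ by a control \eqref{controls}. By Lemma \ref{lem:cond} with $J=[T,\infty)$ and the Cameron--Martin theorem, it suffices to show that $\mathscr N=E$. Suppose that $y_0'=Ay_0+Bv$ on $(0,\infty)$, and that $y_0$ and $v\in L^2$ vanish after time $T$. Then
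$$y(t)=\int_0^\infty k(s)y_0(t+s)\,ds$$
solves $y'=Ay+Bh$ for $t>0$, with $h$ as in \eqref{controls}, and vanishes after $T$. Therefore $y(t)\in\mathscr N$ for $t>0$, and $y(0+)\in\mathscr N$ if this limit exists.

Let $e\perp\mathscr N$. For any $x$ we can choose $y_0$ with $y_0(0)=x$. By \eqref{titch}, $\lb y_0(\cdot),e\rb=0$, so $\lb x,e\rb=0$. Thus $\mathscr N$ is dense.

Let $\Pi$ be the spectral projection for the part of the spectrum of $-A$ in $\{\operatorname{Re}\zeta>1\}$; then $I-\Pi$ has finite rank. Since $|1/\widehat k(\zeta)|=e^{o(|\zeta|)}$ in sectors, the Dunford integral of $e^{-t\zeta}/\widehat k(\zeta)$ around this part of the spectrum defines bounded operators $R(t)$, $t>0$. They decay exponentially as $t\to\infty$ and satisfy
$$R(t+s)=S(s)R(t),\qquad\int_0^\infty k(s)R(t+s)\,ds=S(t)\Pi .$$
In particular they are compact. Fix $0<\e<T-T_0$. Let $y_0(t)=R(t)x$ for $t\le\e$, and steer $R(\e)x$ to $0$ during $[\e,T]$ by the control of minimal norm. Then
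$$y(0+)=\Pi x+\int_\e^\infty k(s)\big(y_0(s)-R(s)x\big)\,ds,$$
and the integral is a bounded linear function of $R(\e)x$. So $\mathscr N$ contains the range of a compact perturbation of the identity, which is closed and of finite codimension. Hence $\mathscr N$ is closed, and $\mathscr N=E$.

(iii) Through the equation, the trajectory after $T$ determines the increments of $[W,B^*e]_H$ after $T$ for $e\in\Dom(A^*)$. Since \eqref{K} fails, $Z|_{[0,T]}$ is almost surely a Borel function of this trajectory, and the function does not depend on $x$. The trajectory therefore determines $S(T)x=Z_T^x-Z_T$, and $S(T)$ is injective.
\end{proof}

For instance, $T_0=0$ as soon as the range of $B$ contains the domain of some power of $A$. In the present setting the restriction of this power to values below $1-\beta$ in \cite[Theorem 3.2]{MN} is thus unnecessary. The next example shows that the same threshold appears for the laws at a single time.

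\begin{example}\label{ex:qa}
Let $A$ be the Dirichlet Laplacian in $L^2(D)$, with $D$ bounded, and suppose that all functions in the range of $B$ vanish on an open set $D'\subset D$. Let $\sigma$ be the probability measure with density
\begin{equation}\label{fp}
f_p(\tau)=c\exp\big(-|\tau|/\log^p(e+|\tau|)\big),\qquad p\ge0 .
\end{equation}
Condition \eqref{K} means $p>1$. For $p\le1$ we claim that $\mu^x_T\perp\mu^0_T$ unless $x=0$ on $D'$.

If the two measures are not singular, then $S(T)x=-\E\eta Z_T$ for some $\eta$ in the closed span of the noise. So $h(t)=\E\eta\dot W_t$ steers $x$ to $0$. We have $\n h^{(n)}(t)\n\le C(\int\tau^{2n}d\sigma)^{1/2}\le(Cn\log n)^n$ for $n\ge2$. The controlled trajectory has the form $y(t)=S(t)x_1+\int_0^\infty S(s)Bh(t-s)\,ds$, and so it obeys such bounds locally in $t>0$. For $e\in C_c^\infty(D')$ we have $\lb y^{(n)}(T),e\rb=\lb y(T),\Delta^ne\rb=0$. The Denjoy--Carleman theorem gives $\lb y(\cdot),e\rb=0$, which proves the claim.
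\end{example}

\section{Observability through a filter}\label{sec:3}

Throughout this section we fix $T>0$ and an outer kernel $k$.

\subsection{A weighted inequality}
The numbers $c_j=4^{-j}\int_{2^{j-1}}^{2^{j+2}}w$, $j\ge0$, are summable. Choose summable $d_j>0$ with $c_j=o(d_j)$ and put
$$q(x)=\frac1x\sum_{j\ge0}\frac{d_j}{\cosh(\frac14\log(2^{-j}x))},\qquad x\ge1 .$$
Then $q$ is integrable, $-\frac54\le xq'/q\le-\frac34$, $x^2|q''|\le Cq$, and
\begin{equation}\label{q}
q(x)\ge cx^{-5/4},\qquad x^{-3}\int_{x/2}^{2x}w=o(q(x))\quad(x\to\infty).
\end{equation}
Multiplying the $d_j$ by a constant, we may assume that $\int_1^\infty q>T$. Define $\Lambda,\g,\alpha$ on $(0,T]$ by
$$t=\int_{\Lambda(t)}^\infty q,\qquad\g=\Lambda^{1/2},\qquad\alpha(t)=\int_t^T\Lambda .$$
Then $\Lambda'=-1/q(\Lambda)$ and $\Lambda''=O(\Lambda^{-1}q(\Lambda)^{-2})$. As $t\to0$ we have $\g\to\infty$ and
\begin{equation}\label{gam}
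\alpha\ge c\g^{3/2},\qquad\Lambda'=O(\g^{5/2}),\qquad\g'=O(\g^{3/2}),\qquad\g''=O(\g^{-1/2}|\Lambda'|).
\end{equation}

\begin{lemma}\label{lem:filter}
Let $M\ge1$ and let $t_1>0$ be sufficiently small. For every $\delta>0$ there are $t_0\in(0,t_1)$ and $C$ such that, for all weights $\rho=\g^ne^{a\g-\alpha}$ with $|a|,|n|\le M$ and all $g\in H^1(0,t_1)$,
$$\n\rho g\n_{L^2(0,t_0)}\le\delta\n\Lambda^{-1}\rho g'\n_{L^2(0,t_1)}+C\n k^\sharp g\n_{L^2(0,t_1)}+C|g(t_1)|,$$
where $k^\sharp g(s)=\int_s^{t_1}k(t-s)g(t)\,dt$.
\end{lemma}

\begin{proof}
All estimates below are uniform in $a$ and $n$. Let $u$ be bounded and compactly supported in $(0,t_0)$, with $\n u/\rho\n_{L^2}=1$. We shall write $u=k*v+r'$ on $(0,t_1)$, where $r\in H^1(0,t_1)$, $r(0)=0$ and
\begin{equation}\label{dec}
\n v\n_{L^2(0,t_1)}\le C,\qquad\n\Lambda r/\rho\n_{L^2(0,t_1)}\le\delta .
\end{equation}
Since $\rho$ is bounded, this also gives $|r(t_1)|\le C$. The lemma then follows by duality from $\int ug=\int v\,k^\sharp g-\int rg'+r(t_1)g(t_1)$.

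\emph{Step 1: passage to the half-plane.} Put $\Theta=-\log\rho$. By \eqref{gam}, $-\Theta'/\Lambda\to1$ and $\Theta''q(\Lambda)\to1$ as $t\to0$. For $x\ge x_0$, with $x_0$ large, let $t(x)$ be the small solution of $-\Theta'(t)=x$, and put $b(x)=\Theta(t(x))+xt(x)$. Then $b'(x)=t(x)>0$ and $\frac12q\le-b''\le2q$. We claim that, for $t_1$ small and $\nu\in\{-\frac38,0,1\}$,
\begin{equation}\label{lap}
\int_{x_0}^\infty x^{2\nu}q(x)^{1/2}e^{2b(x)-2xt}\,dx\asymp\Lambda(t)^{2\nu}\rho(t)^{-2},\qquad0<t\le t_1,
\end{equation}
and that the same holds with lower limit $x_0+1$. Indeed, the concave function $b(x)-xt$ attains its maximum $\Theta(t)$ at $x_t=-\Theta'(t)\sim\Lambda$. On $[\Lambda/2,2\Lambda]$ its second derivative is comparable to $-q(\Lambda)$, and $\Lambda^2q(\Lambda)\ge c\Lambda^{3/4}$. So this interval contributes the stated amount. Outside it, the function is at most $\Theta(t)-c\Lambda q(\Lambda)|x-x_t|$, and the contribution is $O(\rho^{-2}e^{-c\Lambda^{3/4}})$.

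Write $\zeta=x+iy$, $\psi_0=-2b-\frac12\log q$, and $\n\cdot\n_\psi^2=\iint_{x>x_0}|\cdot|^2e^{-\psi}dx\,dy$ for any weight $\psi$. By Plancherel's theorem and \eqref{lap},
\begin{equation}\label{uhat}
\n\widehat u\n_{\psi_0}\le C,\qquad\n x^{-3/8}\widehat u\n_{\psi_0}\le C\Lambda(t_0)^{-3/8}.
\end{equation}
We choose $x_0$ so large that $\Delta\psi_0\ge q-Cx^{-2}\ge\frac34q$.

\emph{Step 2: a subharmonic weight containing the filter.} Let $0\le\chi_0\le1$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $L,R\ge1$ put
$$\Xi(\zeta)=\int_{|\tau|\ge R}\chi_0\Big(\frac{8L|\zeta-i\tau|}{|\tau|}\Big)P(\zeta,\tau)w(\tau)\,d\tau .$$
Then $\Xi\ge0$, and $\Xi=0$ in the sector $|y|\le2Lx$. As $P(\cdot,\tau)$ is harmonic, only those $\tau$ with $|\zeta-i\tau|\asymp|\tau|/L$ contribute to $\Delta\Xi$. Hence
$$|\Delta\Xi(\zeta)|\le CL^3\int_{\{|\zeta|/2\le|\tau|\le2|\zeta|,\ |\tau|\ge R\}}|\tau|^{-3}w(\tau)\,d\tau .$$
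By \eqref{q} we can choose $R=R(L)$ so that this is at most $\frac18q(|\zeta|)\le\frac18q(x)$. Then $\psi=\psi_0-2\Xi$ satisfies $\Delta\psi\ge\frac12q(x)$. Where the cut-off differs from $1$ we have $|\zeta-i\tau|\ge\max\{x,|\tau|/(8L)\}$. Consequently, uniformly in $y$,
\begin{equation}\label{rest}
Pw(\zeta)-\Xi(\zeta)\le CL^2Pw(x)+C_R=o(x)\qquad(x\to\infty).
\end{equation}

\emph{Step 3: the decomposition.} Let $\chi(\zeta)=\chi_0(|y|/(Lx))$, so that $|\bar\partial\chi|\le C/x$. H\"ormander's theorem \cite{Ho} states that on a plane domain with a $C^2$ weight satisfying $\Delta\psi>0$, the equation $\bar\partial s=g_0$ has a solution with $\iint|s|^2e^{-\psi}\le4\iint|g_0|^2e^{-\psi}/\Delta\psi$. We apply it to $g_0=\widehat u\,\bar\partial\chi$. Since $\psi=\psi_0$ on the support of $\chi$, \eqref{q} and \eqref{uhat} give
$$\n s\n_{\psi_0}\le\n s\n_\psi\le C\Lambda(t_0)^{-3/8},$$
with $C$ independent of $L$. The function $\chi\widehat u-s$ is holomorphic and $\n\chi\widehat u-s\n_\psi\le C$. Put $V=(\chi\widehat u-s)/\widehat k$. By \eqref{outer}, \eqref{rest}, \eqref{q} and $b\ge b(x_0)$,
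$$\iint_{x>x_0}|V|^2e^{-2\e x}\,dx\,dy\le C_{\e,L}\qquad\text{for every }\e>0 .$$
By the mean value inequality, $e^{-\e\zeta}V$ belongs to the Hardy space $H^2$ of $\{x>x_0+1\}$. As $\e$ is arbitrary, the Paley--Wiener theorem shows that $V=\widehat v$, where $v$ is supported in $\R_+$ and $\n e^{-(x_0+1)t}v\n_{L^2}\le C_L$.

Let $r(t)=\int_0^t(u-k*v)$. For $x>x_0+1$ we have $\widehat r=((1-\chi)\widehat u+s)/\zeta$. Moreover $x/|\zeta|\le1/L$ where $\chi\ne1$. Thus \eqref{lap} with $\nu=1$ gives
$$\n\Lambda r/\rho\n_{L^2(0,t_1)}\le C\big(L^{-1}+\Lambda(t_0)^{-3/8}\big),$$
with $C$ independent of $L$ and $t_0$. Taking $L$ large and $t_0$ small proves \eqref{dec}.
\end{proof}

\subsection{The observability inequality}
Let $D\subset\R^d$ be a bounded connected open set with smooth boundary, and let $\ell\ge d$ be an integer. From now on we work in one of two settings.
\begin{itemize}
\item[(RD)] $\LL=L^2(D;\R^N)$, $A$ is the Dirichlet Laplacian, and $U=H_0^\ell(O;\R^N)$ for some non-empty open set $O\subset D$.
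\item[(NS)] $d=2$, $\LL$ is the space of solenoidal $L^2$ fields tangent to $\partial D$, $-A$ is the Stokes operator with no-slip condition, and $U=\Dom((-A)^{\ell/2})$.
\end{itemize}
We write $\Pi$ for the orthogonal projection of $L^2$ onto $\LL$. The time dependence of the controls is described by a Hilbert space $\K$, continuously included in $L^2(0,T)$.

\begin{assumption}\label{ass:K}
{\rm(a)} For some $t_*>0$ the map $v\mapsto k*v$ is bounded from $L^2(0,t_*)$ to $\K$. {\rm(b)} For each $s\in(0,T)$, the bounded elements of $\K$ that vanish on $(0,s)$ are dense in $L^5(s,T)$.
\end{assumption}

By \eqref{titch}, the space $\K=\{k*v:v\in L^2(0,T)\}$ with norm $\n v\n_{L^2}$ is an example. Let $\U=\K\overline\otimes U\subset L^2(0,T;U)$ and $\W=H^1(0,T;\LL)\cap L^2(0,T;\Dom(A))$, and put
$$|\vp|_*=\sup\Big\{\int_0^T\lb h,\vp\rb_\LL\,dt:\ \n h\n_\U\le1\Big\}.$$
Norms of functions of $(t,\xi)$ without a subscript are taken in $L^2((0,T)\times D)$.

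\begin{proposition}\label{prop:obs}
Let Assumption \ref{ass:K} hold. There is a weight $\vt(t,\xi)=e^{a(\xi)\g(t)-\alpha(t)}$, with $a$ smooth on $\overline D$ and $a=0$ in case {\rm(NS)}, with the following property. For each $M$ there is $C$ such that
$$\n\vt\vp\n+\n\vt\nabla\vp\n+\n\vp(T)\n_\LL\le C\big(\n\vt\mathcal P\vp\n+|\vp|_*\big),\qquad\vp\in\W,$$
whenever $\mathcal P\vp=\vp'-A\vp-\Pi(V_0\vp+V_1\nabla\vp)$ with measurable matrices $V_i(t,\xi)$ bounded by $M$.
\end{proposition}

\begin{proof}
For a small $t_1\le t_*$ and for $s\in(0,T)$ put
\begin{align*}
\mathcal E^2&=\int_0^{t_1}\!\!\int_D\vt^2\big(\g^3|\vp|^2+\g|\nabla\vp|^2+\g^{-1}|\vp'|^2\big),\\
|\vp|_s&=\n\vp\n_{C([s,T];\LL)}+\n\nabla\vp\n_{L^2((s,T)\times D)}.
\end{align*}

\emph{Step 1: a Carleman estimate.} Let $O_0$ be a ball with closure in $O$ in case (RD), and $O_0=D$ in case (NS). We show that
\begin{equation}\label{carl}
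\mathcal E^2\le C\n\vt(\vp'-A\vp)\n^2+C\int_0^{t_1}\!\!\int_{O_0}\g^3\vt^2|\vp|^2+C|\vp|_{t_1}^2 .
\end{equation}
A cut-off in time, which produces the last term, allows us to assume that $\vp=0$ for $t\ge2t_1$. By \eqref{gam}, $\vt$ vanishes at $t=0$ faster than any power of $1/\g$.

In case (RD) we argue componentwise. Choose a smooth $\eta$, positive in $D$ and zero on $\partial D$, without critical points in $\overline D\setminus O_0$ \cite[Lemma 1.1]{FI}. Let $a=e^{\lambda\eta}$ with $\lambda\ge1$, and $\psi=\vt\vp$. Then $\vt(\vp'-\Delta\vp)=L_1\psi+L_2\psi$, where
$$L_1=-\Delta-p,\qquad p=\g^2|\nabla a|^2+\Lambda+\g'a,\qquad L_2=\partial_t+2\g\nabla a\cdot\nabla+\g\Delta a .$$
Integration by parts gives
\begin{align*}
2\lb L_1\psi,L_2\psi\rb={}&\iint4\g\nabla^2a(\nabla\psi,\nabla\psi)+\big(\partial_tp+2\g\nabla a\cdot\nabla p-\g\Delta^2a\big)\psi^2\\
&-2\int\!\!\int_{\partial D}\g\,\partial_\nu a\,|\partial_\nu\psi|^2 .
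\end{align*}
The boundary term is non-negative. By \eqref{gam}, the coefficient of $\psi^2$ is
$$\g^3\big(4\nabla^2a(\nabla a,\nabla a)+o(1)\big)\ge\g^3\big(4\lambda^4a^3|\nabla\eta|^4-C\lambda^3a^3-o(1)\big).$$
Here $C$ does not depend on $\lambda$, and $o(1)$ refers to $t\to0$ with $\lambda$ fixed. Also $\nabla^2a\ge-C\lambda a$. Since $\Lambda=\g^2$, for any fixed $\e>0$ we have
\begin{align*}
\iint\lambda\g a|\nabla\psi|^2&=\lb L_1\psi,\lambda\g a\psi\rb+\iint\lambda\g(ap+\tfrac12\Delta a)\psi^2\\
&\le\e\n L_1\psi\n^2+\iint\g^3\big(C\lambda^3a^3+o(1)\big)\psi^2 .
\end{align*}
Altogether,
$$\n\vt(\vp'-\Delta\vp)\n^2\ge\n L_2\psi\n^2+\iint\g|\nabla\psi|^2+\g^3\big(4\lambda^4a^3|\nabla\eta|^4-C\lambda^3a^3-o(1)\big)\psi^2 .$$
Take $\lambda$ large and then $t_1$ small, so that the last bracket is at least $1$ outside $O_0$. We recover $\psi'$ from $L_2\psi$ and use $\vt\vp'=\psi'-(\Lambda+\g'a)\psi$ and $\vt\nabla\vp=\nabla\psi-\g\psi\nabla a$. This gives \eqref{carl}.

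In case (NS) put $\psi=\g^{-1/2}\vt\vp$. Then $\psi'-A\psi=\g^{-1/2}\vt(\vp'-A\vp)+O(\Lambda)\psi$. Now \eqref{carl} follows from $\n\psi'\n^2+\n A\psi\n^2=\n\psi'-A\psi\n^2$ and $\n\g\nabla\psi\n^2\le\n\Lambda\psi\n\,\n A\psi\n$.

\emph{Step 2: the local term.} Let $\e>0$ be small and $I_j=\{t<t_0:2^j\le\g(t)<2^{j+1}\}$ for $j\ge0$, with $t_0$ to be given by Lemma \ref{lem:filter}. In case (RD) let $J_j$ be mollification in $\xi$ at scale $\e2^{-j}$. In case (NS) let it be the spectral projection of $-A$ for $[0,4^j\e^{-2}]$. In both cases, at a fixed time,
\begin{align*}
\n\vt(e-J_je)\n_{L^2(O_0)}&\le C\e2^{-j}\n\vt\nabla e\n_{L^2(D)}&&(t\in I_j),\\
\n\vt J_je\n_{L^2(O_0)}&\le\exp(2^{-j}\g)\n\vt e\n_{L^2(D)}&&(t\le t_1),\\
\n J_je\n_{L^2(O_0)}&\le C_\e2^{j\ell}\n e\n_{U^*}.
\end{align*}
For $\xi\in O_0$ we apply Lemma \ref{lem:filter} to the components of $J_j\vp(\cdot,\xi)$, with the weight
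$$\rho=\g^{\ell+5/2}e^{(a(\xi)-2^{1-j})\g-\alpha}=2^{j(\ell+1)}s_j^{\ell+1}e^{-2s_j}\g^{3/2}\vt,\qquad s_j=2^{-j}\g .$$
We divide by $2^{j(\ell+1)}$, square and integrate over $O_0$. Since $J_j$ commutes with $k^\sharp$,
\begin{align*}
\int_{I_j}\!\int_{O_0}\g^3\vt^2|J_j\vp|^2\le{}&C\delta^2\int_0^{t_1}\!\!\int_Ds_j^{2\ell+2}e^{-2s_j}\g^{-1}\vt^2|\vp'|^2\\
&+C_{\delta,\e}4^{-j}\big(\n k^\sharp\vp\n^2_{L^2(0,t_1;U^*)}+|\vp|_{t_1}^2\big).
\end{align*}
The sum $\sum_js_j^{2\ell+2}e^{-2s_j}$ is bounded uniformly in $t$. Testing with $h=k*v$, $v\in L^2(0,t_1;U)$, shows that $\n k^\sharp\vp\n_{L^2(0,t_1;U^*)}\le C(|\vp|_*+|\vp|_{t_1})$. So the local term in \eqref{carl} is at most $C(\e^2+\delta^2)\mathcal E^2+C_{\delta,\e}(|\vp|_*^2+|\vp|_{t_0}^2)$. We fix $\e$ and $\delta$ small and absorb the first term. The terms with $V_0,V_1$ are absorbed near $t=0$, where $\g$ is large. Thus for some $s>0$ depending on $M$,
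\begin{equation}\label{almost}
\n\vt\vp\n+\n\vt\nabla\vp\n\le C\big(\n\vt\mathcal P\vp\n+|\vp|_*+|\vp|_s\big).
\end{equation}

\emph{Step 3: compactness and uniqueness} (as in \cite{BLR}). It remains to bound $|\vp|_s$ by the other two terms on the right. If this is impossible, there are $\vp_n$ and $\mathcal P_n$ with $|\vp_n|_s=1$ and $\n\vt\mathcal P_n\vp_n\n+|\vp_n|_*\to0$. By \eqref{almost} and maximal regularity, $(\vp_n)$ is bounded in $H^1(s',T;\LL)\cap L^2(s',T;\Dom(A))$ for every $s'>0$. Along a subsequence, $|\vp_n-\vp|_{s'}\to0$ for all $s'>0$ and the coefficients converge weakly$^*$.

The limit satisfies $|\vp|_s=1$ and $\mathcal P\vp=0$ for an operator of the same form. It annihilates all $h\in\U$ that vanish near $0$. By Assumption \ref{ass:K}(b), $\vp=0$ in case (NS), and $\vp=0$ on $(0,T)\times O$ in case (RD). A solution of $|\vp'-\Delta\vp|\le C(|\vp|+|\nabla\vp|)$ which vanishes on $(0,T)\times O$ vanishes on $(0,T)\times D$ (see \cite{SS}; the Carleman estimate used there applies componentwise). In both cases we reach a contradiction.
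\end{proof}

\section{Strong Feller property for semilinear equations}\label{sec:4}

We now consider \eqref{sem}. In case (RD) we take $E=C_0(D;\R^N)$ and $E_-=L^{2d}(D;\R^N)$. The nonlinearity is the Nemytskii operator of a map $F\in C^2(\R^N;\R^N)$ such that, for every $R$,
$$u\cdot F(u+v)\le C_R(1+|u|^2),\qquad u\in\R^N,\ |v|\le R .$$
In case (NS) we take $F(u)=-\Pi(u\cdot\nabla u)$, $E=\Dom((-A)^{3/4})\subset L^\infty\cap W^{1,4}$ and $E_-=\LL$. Other viscosities reduce to this one by scaling.

In both cases $F:E\to E_-$ is $C^1$ and $\n S(t)\n_{\mathscr L(E_-,E)}\le Ct^{-3/4}$. In particular $g\mapsto S*g$ is bounded from $L^5(0,T;E_-)$, and also from $L^2(0,T;U)$, into $\Omega$. For $(x,\omega)\in E\times\Omega$ the equation
$$X=S(\cdot)x+S*F(X)+\omega$$
has a unique solution $X(x,\omega)\in C([0,T];E)$, and it is a $C^1$ function of $(x,\omega)$. This is standard: blow-up is excluded by the maximum principle for $|X-\omega|^2$ in case (RD), and by the energy and enstrophy estimates for $X-\omega$ in case (NS). We impose the following condition on the noise.
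\begin{itemize}
\item[(B)] The range of $B\in\mathscr L(H,\LL)$ contains $U$, and $Z$ has continuous paths in $E$.
\end{itemize}
Then $X^x=X(x,Z)$ solves \eqref{sem}. Let $\bar\nu_T^x$ be the law of $(X^x_{T+t})_{t\ge0}$ on $C(\R_+;E)$. We can now state the main result.

\begin{theorem}\label{thm:main}
Assume {\rm(B)}, in either setting. For each $T>0$ the following statements are equivalent:
\begin{enumerate}
\item[\rm(i)] Krein's condition \eqref{K} holds.
\item[\rm(ii)] The map $x\mapsto\bar\nu_T^x$ is continuous in total variation (strong Feller property).
\item[\rm(iii)] There exist $x\ne y$ such that $\bar\nu^x_T$ and $\bar\nu_T^y$ are not mutually singular.
\end{enumerate}
In case {\rm(NS)}, and in case {\rm(RD)} with $F$ globally Lipschitz, they are also equivalent to:
\begin{enumerate}
\item[\rm(iv)] The measures $\bar\nu_T^x$, $x\in E$, are equivalent.
\end{enumerate}
\end{theorem}

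Statements (ii) and (iv) pass, of course, to the laws of $X_T^x$. The proof uses two lemmas, valid for any $k$ and $\K$ satisfying Assumption \ref{ass:K}. \emph{From now on we reverse time, $t\mapsto T-t$, in $\vt$ and $\U$}, so that $\vt$ vanishes at $t=T$.

Let $\G$ be the space of those $g\in L^5(0,T;E_-)$ for which
$$\Big|\int_0^T\lb g,\vp\rb\,dt\Big|\le C\big(\n\vt\vp\n+\n\vt\nabla\vp\n\big),\qquad\vp\in\W .$$
Let $\Y$ be the space of pairs $\zeta=(z,h)\in C([0,T];E)\times\U$ such that $\n z/\vt\n<\infty$ and $z'-Az-h\in\G$ in the mild sense. Both are Banach spaces under their natural norms. For $(z,h)\in\Y$ we have $z(T)=0$, because $\vt^{-2}\ge c\Lambda(T-t)$ and $\int_0^T\Lambda=\infty$ by \eqref{gam}. With $X=X(x,\omega)$ define
$$\Phi(x,\omega,\zeta)=\big(z'-Az-h-F(X+z)+F(X),\ z(0)\big).$$
This is a $C^1$ map from $E\times\Omega\times\Y$ to $\G\times E$. Indeed, in case (RD) the difference $F(X+z)-F(X)$ is the product of $z$ with the matrix $\int_0^1F'(X+\theta z)\,d\theta$, which is a $C^1$ function of $(X,z)$ in the supremum norm. In case (NS) it equals $-\Pi\operatorname{div}(X\otimes z+z\otimes X+z\otimes z)$. In both cases the products are bounded bilinear maps into $\G$.

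\begin{lemma}\label{lem:ift}
For each $(x_0,\omega_0)\in E\times\Omega$ there is a $\U$-valued $C^1$ map $\hh=\hh(x,\omega,\zeta,g,e)$ with bounded derivative, defined on a product of balls around $(x_0,\omega_0,0,0,0)$ in $E\times\Omega\times\Y\times\G\times E$, such that:
\begin{enumerate}
\item[\rm(a)] $X_T(x+e,\omega+S*(g+\hh))=X_T(x,\omega)$;
\item[\rm(b)] $\hh=h$ whenever $\zeta=(z,h)$ and $\Phi(x,\omega,\zeta)=(g,e)$;
\item[\rm(c)] $\n D_\omega(S*\hh)\n_{\mathscr L(\Omega)}\le\frac12$ and $\n\hh(x,\omega,0,0,e)\n_\U\le C_*\n e\n_E$.
\end{enumerate}
In case {\rm(RD)} with $F$ globally Lipschitz, $C_*$ does not depend on $(x_0,\omega_0)$.
\end{lemma}

\begin{proof}
Let $X=X(x_0,\omega_0)$ and $\mathcal P\vp=-\vp'-A\vp-F'(X)^*\vp$. After time reversal this operator has the form required in Proposition \ref{prop:obs}. Hence, for $(g,e)\in\G\times E$, the quantity $\int\lb g,\vp\rb\,dt+\lb e,\vp(0)\rb$ is a bounded linear functional of $(\vt\mathcal P\vp,\vp)\in L^2(0,T;\LL)\times\U^*$. Extend it by zero on the orthogonal complement of these pairs. The Riesz theorem gives $z$ and $h\in\U$, linear in $(g,e)$, with $\n z/\vt\n+\n h\n_\U\le C\n(g,e)\n$ and
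$$\int_0^T\lb z,\mathcal P\vp\rb\,dt=\int_0^T\lb g+h,\vp\rb\,dt+\lb e,\vp(0)\rb,\qquad\vp\in\W .$$
We may prescribe $\vp(T)=0$ and an arbitrary $\mathcal P\vp\in L^2(0,T;\LL)$. So $z$ is the mild solution of $z'=Az+F'(X)z+g+h$, $z(0)=e$, and it belongs to $C([0,T];E)$. Thus $R(g,e)=(z,h)$ is a bounded right inverse of $D_\zeta\Phi(x_0,\omega_0,0)$. For Lipschitz $F$ its norm is bounded independently of $(x_0,\omega_0)$.

By the implicit function theorem, the equation $\Phi(x,\omega,\zeta+R\eta)=(g,e)$ has a locally unique $C^1$ solution $\eta$ near $0$. Write $\zeta+R\eta=(\tilde z,\hh)$. Then $X(x,\omega)+\tilde z$ is the solution with data $(x+e,\omega+S*(g+\hh))$, and $\tilde z(T)=0$. This is (a). Local uniqueness gives (b). In particular $\hh(x,\omega,0,0,0)=0$, so that $D_\omega\hh=0$ at the base point, while $\n D_e\hh\n\le\n R\n$ there. Shrinking the balls gives (c) with $C_*=2\n R\n$.
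\end{proof}

\begin{lemma}\label{lem:gauss}
Let $G$ be a centred Gaussian variable in $\Omega$ such that $h\mapsto S*h$ is bounded from $\U$ into its RKHS $\HH$. For $m\in\Omega$ let $Q(x,m)$ be the law of $X_T(x,m+G)$. Then $x\mapsto Q(x,m)$ is continuous in total variation. In case {\rm(NS)}, and in case {\rm(RD)} with $F$ globally Lipschitz, the measures $Q(x,m)$, $x\in E$, are equivalent.
\end{lemma}

\begin{proof}
Let $\pi$ be the law of $m+G$. We work on its support $\Omega_m=m+\overline\HH$ and use the following case of Ramer's theorem \cite{Ra}, \cite[Chapter 6]{Bo}. Let $K$ be a Fr\'echet $C^1$ map from an open ball of $\Omega_m$ into $\HH$, with $\n DK\n_{\mathscr L(\overline\HH)}\le\frac12$. Then $I+K$ is a homeomorphism onto an open set, and for Borel subsets $C$ of the ball
\begin{equation}\label{ramer}
\pi((I+K)C)=\int_C\big|{\det}_2(I+D_\HH K)\big|\exp\big(-\delta K-\tfrac12\n K\n_\HH^2\big)\,d\pi .
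\end{equation}
Here $\delta$ is the (local) Gaussian divergence, and the integrand is positive. The Hilbert--Schmidt hypothesis of the theorem is automatic, since restriction to $\HH$ maps $\mathscr L(\overline\HH,\HH)$ boundedly into the Hilbert--Schmidt operators.

For a Borel set $\Gamma\subset E$ put $\Gamma_x=\{\omega\in\Omega_m:X_T(x,\omega)\in\Gamma\}$.

\emph{Continuity.} Let $x_n\to x$ and $\e>0$. Choose finitely many disjoint compact sets $C_i$ of total measure at least $1-\e$, each contained in the $\omega$-ball of a map $\hh_i$ from Lemma \ref{lem:ift} with $x_0=x$. Put $K_n^i(\omega)=S*\hh_i(x,\omega,0,0,x_n-x)$. Then $K^i_n\to0$ uniformly, and $DK_n^i\to0$ pointwise and boundedly. After multiplication by a Lipschitz cut-off equal to $1$ near $C_i$, these maps tend to $0$ in the Gaussian Sobolev space $W^{1,2}(\pi;\HH)$. Hence the integrand in \eqref{ramer} tends to $1$ in measure on $C_i$. For large $n$ the sets $(I+K_n^i)C_i$ are disjoint, and Lemma \ref{lem:ift}(a) gives
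$$\pi(\Gamma_{x_n})\ge\sum_i\pi\big((I+K^i_n)(C_i\cap\Gamma_x)\big)\ge\pi(\Gamma_x)-\e-o(1),$$
uniformly in $\Gamma$. This proves continuity.

\emph{Equivalence.} Let $\Sigma_x$ be the closed support of the restriction of $\pi$ to $\Gamma_x$. By \eqref{ramer} and Lemma \ref{lem:ift}(a), on the domain of any of the maps $\hh$ we have
\begin{equation}\label{move}
\omega\in\Sigma_x,\ g\in\G\cap\U\quad\Longrightarrow\quad\omega+S*\big(g+\hh(x,\omega,\zeta,g,e)\big)\in\Sigma_{x+e}.
\end{equation}
Given $\omega_0\in\Sigma_x$ and $y\in E$, we must show that $\Sigma_y\neq\emptyset$. Put $x_\theta=x+\theta(y-x)$ for $\theta\in[0,1]$.

a) \emph{The Lipschitz case.} Bounded subsets of $\HH$ are relatively compact in $\Omega$. So the set of points $(x_\theta,\omega_0+S*h)$ with $\n h\n_\U\le C_*\n y-x\n_E$ is relatively compact. For large $n$, therefore, \eqref{move} applies at each of its points with $\zeta=0$, $g=0$ and $e=(y-x)/n$. We apply it $n$ times, starting from $(x,\omega_0)$. By Lemma \ref{lem:ift}(c) we never leave the set, and we end at a point of $\{y\}\times\Sigma_y$.

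b) \emph{The case} (NS). Let $\chi$ be smooth, with $\chi(0)=1$ and $\chi=0$ on $[T/2,T]$. With $X=X(x,\omega_0)$ put
$$z_\theta(t)=\theta\chi(t)S(t)(y-x),\qquad g_\theta=z_\theta'-Az_\theta-F(X+z_\theta)+F(X),$$
and $\omega_\theta=\omega_0+S*g_\theta$. Then $X(x_\theta,\omega_\theta)=X+z_\theta$. For $\theta,\theta'\in[0,1]$ let $\zeta=(z_{\theta'}-z_\theta,0)$, $g=g_{\theta'}-g_\theta$ and $e=x_{\theta'}-x_\theta$, so that $\Phi(x_\theta,\omega_\theta,\zeta)=(g,e)$. By compactness of $[0,1]$, if $|\theta'-\theta|$ is below a fixed positive number then $(x_\theta,\omega_\theta,\zeta,g,e)$ lies in the domain of some $\hh$. By Lemma \ref{lem:ift}(b), $\hh$ vanishes at this point.

Since $U$ is dense in $\LL$, Assumption \ref{ass:K}(b) provides $g_n\in\U$, vanishing on $[T/2,T]$, which converge to $g$ in $L^5(0,T;\LL)$ and hence in $\G$. If $\omega_\theta\in\Sigma_{x_\theta}$, we apply \eqref{move} to $g_n$ and let $n\to\infty$. This gives $\omega_{\theta'}\in\Sigma_{x_{\theta'}}$. After finitely many steps we obtain $\omega_1\in\Sigma_y$.
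\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(i) $\Rightarrow$ (ii), (iv): Take $k$ as in \eqref{controls} and $\K=k*L^2(0,T)$. By (B) and the closed graph theorem, $B$ has a bounded right inverse from $U$ to $H$. So the elements of $\U$ are restrictions to $(0,T)$ of functions $Bh$ with $h$ as in \eqref{controls}. By Lemma \ref{lem:cond} with $J=[T,\infty)$, the conditional law of $X_T^x$ given $\F_J$ is $Q(x,m)$, and Lemma \ref{lem:gauss} applies. The trajectory after $T$ is a measurable function of $X^x_T$ and of the noise on $J$. Hence
$$\n\bar\nu^x_T-\bar\nu_T^y\n_{\rm TV}\le\E\n Q(x,m)-Q(y,m)\n_{\rm TV},$$
and (ii) follows by dominated convergence. Likewise, equivalence of the conditional laws gives (iv).

Each of (ii) and (iv) implies (iii).

(iii) $\Rightarrow$ (i): Suppose that \eqref{K} fails. As in the proof of Theorem \ref{thm:lin}(iii), there is a Borel map $\Psi$, independent of $x$, with $Z|_{[0,T]}=\Psi(X^x_{T+\cdot})$ almost surely. Thus $\bar\nu_T^x$ is carried by the set of paths $u$ with $u(0)=X_T(x,\Psi(u))$. The difference $z$ of two solutions with the same $\omega$ satisfies $\n z'-Az\n_\LL\le C\n(-A)^{1/2}z\n_\LL$. For this inequality, $z(T)=0$ implies $z=0$ \cite{BT}. So the carrying sets are pairwise disjoint.
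\end{proof}

\begin{example}
Suppose that the scalar process with spectral measure $\sigma$ has continuous paths. Let $H=U$ with $\ell$ large, and let $B$ be the inclusion. By the Hilbert--Schmidt property of Sobolev embeddings, $BW$ and $ABW$ are continuous in $E$. Hence so is $Z=BW+S*ABW$, and (B) holds. The theorem applies, in any dimension, to the Allen--Cahn and real Ginzburg--Landau equations, $F(u)=u-|u|^2u$, with a noise acting only in a small ball. For $F(u)=\kappa\sin u$ and for Navier--Stokes it also gives equivalence of laws. Every Hurst parameter $\beta\in(0,1)$ is admissible. The spectral density $e^{-|\tau|^\theta}$ is admissible exactly for $\theta<1$, and the density \eqref{fp} exactly for $p>1$. For the covariances $(1+t^2)^{-1}$ and $e^{-t^2}$ the measures $\bar\nu^x_T$ are pairwise singular for all $T$.
\end{example}

\section{Convergence to equilibrium}\label{sec:5}

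For the large-time behaviour we strengthen \eqref{K} as follows.
\begin{itemize}
\item[(K$_+$)] There is a non-decreasing $\varrho\ge0$ on $\R_+$ such that
$$\int_0^\infty\frac{\varrho(\tau)}{1+\tau^2}\,d\tau<\infty,\qquad\int_\R\frac{e^{-\varrho(|\tau|)}}{f(\tau)}\,d\tau<\infty .$$
\end{itemize}
This holds for every fBm. It is equivalent to \eqref{K} if $1/f$ is locally integrable and $f$ is non-increasing for large $\tau$. A solution $\bar X$ is called \emph{stationary} if it is jointly stationary with the increments of $W$. It is called \emph{non-anticipating} if $\bar X_0$ and $W$ are conditionally independent given $\F_{(-\infty,0]}$.

\begin{theorem}\label{thm:erg}
Assume {\rm(B)} and {\rm(K$_+$)}. In case {\rm(RD)} assume also that $F$ is globally Lipschitz and that $u\cdot F(u)\le c_0|u|^2+C$, with $c_0$ less than the first eigenvalue of $-A$. Then there is a non-anticipating stationary solution $\bar X$, unique in law, and
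$$\lim_{T\to\infty}\big\n\bar\nu_T^x-\operatorname{Law}\big((\bar X_t)_{t\ge0}\big)\big\n_{\rm TV}=0\qquad\text{for every }x\in E .$$
\end{theorem}

\begin{proof}
We may assume that $B$ is injective. We normalise the total variation distance so that it equals $1$ for singular probability measures.

\emph{Step 1: controls with compact support.} Let $T=1$. Let $\K$ consist of the $h\in L^2(\R)$ supported in $[0,1]$ with $\n h\n_\K^2=\n h\n_{L^2}^2+\n h\n_f^2<\infty$. We use Ingham's construction \cite{In}. Let $k_n$ be the infinite convolution in which, for each $j\ge n$, the uniform density on $[0,6\cdot2^{-j}]$ occurs $\lceil\varrho(2^{j+1})\rceil+j$ times. It is a probability density whose support shrinks to $\{0\}$ as $n\to\infty$, and $|\widehat k_n(i\tau)|\le C_ne^{-\varrho(|\tau|)}(1+|\tau|)^{-1}$. Each factor is an outer kernel, and by monotone convergence in \eqref{outer} so is $k_n$. Moreover $\n k_n*v\n_f\le\n k_n\n_f\n v\n_{L^1}<\infty$ for $v\in L^1$. Hence Assumption \ref{ass:K}(a) holds with $k=k_n$ for one large $n$, and (b) follows by mollification.

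Apply Lemma \ref{lem:cond} on $[n,n+1]$ with $J=J_n:=\R\setminus(n,n+1)$. The corresponding means $m_n$ all have the same law, and Lemma \ref{lem:gauss} applies to the kernel $Q$, which does not depend on $n$. For each compact $C\subset E$ it gives
\begin{equation}\label{doeb}
\Delta_C(m):=\max_{x,y\in C}\n Q(x,m)-Q(y,m)\n_{\rm TV}<1,\qquad m\in\Omega .
\end{equation}

\emph{Step 2: tightness and existence.} We use the damping argument of \cite{CF}. Since $S$ is exponentially stable, the stationary process $\bar Z_t=\int_{-\infty}^tS(t-s)B\,dW_s$ is continuous in $E$. The process
$$Y_t=\bar Z_t-\kappa\int_0^\infty e^{-\kappa s}S(s)\bar Z_{t-s}\,ds$$
solves $dY=(A-\kappa)Y\,dt+B\,dW$, and $\E\n Y_0\n_E^2\to0$ as $\kappa\to\infty$. In both settings $v=X^x-Y$ satisfies
$$\frac d{dt}\n v\n_\LL^2\le\big(C\n Y\n_E^2-2c\big)\n v\n_\LL^2+C_\kappa\big(1+\n Y\n_E^4\big),$$
with $c,C>0$ independent of $\kappa$. Fix $t$. By the maximal ergodic inequality, outside an event of probability at most $C\E\n Y_0\n_E^2/c$ we have $C\int_s^t\n Y\n_E^2\le c(t-s)$ for all $s\le t$. Gronwall's lemma now shows that $\n X_t^x\n_\LL$ is bounded in probability, uniformly in $t$. By parabolic smoothing over unit time intervals, $(X_t^x)_{t\ge0}$ is tight in $E$.

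We apply the Krylov--Bogoliubov argument to the laws of $(\bar Z_{t+\cdot},X^x_t)$ on $C(\R;E)\times E$ and obtain a stationary solution. Non-anticipation is expressed by the identities
$$\E\big[\phi_1(\bar X_0)\big(\phi_2(\bar Z)-\E(\phi_2(\bar Z)|\F_{(-\infty,0]})\big)\big]=0$$
for bounded continuous $\phi_1,\phi_2$. They hold for the approximating laws, and they pass to the limit because the first marginal is fixed.

\emph{Step 3: convergence.} Let $\bar X$ be any non-anticipating stationary solution, and let $X^x$ be driven by the same noise. Let $\Gamma$ belong to the tail $\sigma$-algebra of $C(\R_+;E)$, and let $\mathscr R_n$ be generated by $\bar X_0$ and $\F_{J_n}$. Whether a solution belongs to $\Gamma$ is decided by its value at time $n+1$ and the noise after $n+1$. So there is an $\mathscr R_n$-measurable random set $\Gamma_n\subset E$ such that
$$\mathbb P(X^x\in\Gamma|\mathscr R_n)=Q(X_n^x,m_n)(\Gamma_n),\qquad\mathbb P(\bar X\in\Gamma|\mathscr R_n)=Q(\bar X_n,m_n)(\Gamma_n).$$
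The $\sigma$-algebras generated by $\bar X_0$ and $\F_{(-\infty,n]}$ are contained in $\mathscr R_n$ and increase to one for which both solutions are measurable. Hence the left-hand sides converge in $L^2$ to ${\bf1}_\Gamma(X^x)$ and ${\bf1}_\Gamma(\bar X)$.

Given $\e>0$, by Step 2 and \eqref{doeb} there are a compact set $C$ and $\delta>0$ such that, for each $n$, with probability at least $1-\e$ we have $X_n^x,\bar X_n\in C$ and $\Delta_C(m_n)\le1-\delta$. On this event the two conditional probabilities differ by at most $1-\delta$. So the two indicators differ with probability at most $\e$. Thus the laws of $X^x$ and $\bar X$ agree on the tail $\sigma$-algebra. By the reverse martingale theorem, the total variation distance between their restrictions to the future of $T$ tends to $0$. This proves convergence, and with it uniqueness.
\end{proof}

\begin{remark}
(i) If \eqref{K} fails, the conclusion of Theorem \ref{thm:erg} is false by Theorem \ref{thm:main}. For spectral densities that are non-increasing on $(0,\infty)$, Krein's condition is therefore necessary and sufficient for it. We do not know whether \eqref{K} alone suffices for arbitrary $f$, and the proof gives no rate of convergence.

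(ii) We have not treated the Navier--Stokes equations with a localised noise. The proof of Proposition \ref{prop:obs} needs a bound for $\vp'$ with a weight depending on $\xi$, and the pressure obstructs it.
\end{remark}

\end{document}
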